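\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Hdim}{\dim_{\mathrm H}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{The dimension of the boundary of a hyperbolic component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

We determine the Hausdorff dimension of the boundary of every hyperbolic
component in the space of rational maps of a given degree. Only two values
occur. If each attracting cycle attracts a single critical point, the
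boundary is a semi-algebraic hypersurface. In every other case it has the
dimension of the whole space. The same holds for polynomials with connected
Julia set. For these spaces, this proves a conjecture of Milnor in the
strongest possible form.

The proof has two parts. By spinning and pinching we reach a boundary map
for which a critical orbit falls onto a parabolic cycle with many petals.
Nearby hyperbolic maps have a Cantor set of dimension almost two in the
boundary of an attracting basin, and we steer the critical orbit to each
point of this set from inside the component.

\subsection{Definitions}

\noindent{\bf Notation.} Fix $d\ge 2$. The space $\PP$ is either $\Rat_d$ or
$\Poly_d$, and $\dim\PP$ is its \emph{real} dimension. For polynomials, only
finite critical points are counted. A \emph{hyperbolic component} $\HH$ is a
connected component of the set of hyperbolic maps in $\PP$. It is invariant
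under conjugation, so $\partial\HH$ has the same codimension in $\PP$ as in
moduli space. We write $\Hdim$ for Hausdorff dimension.

\medskip
\noindent{\bf Disjoint type. Genericity.} The component $\HH$ is of
\emph{disjoint type} if its maps have $2d-2$ attracting cycles (for
polynomials, $d-1$ finite ones). A map is \emph{generic} if its critical
points are simple and have infinite, pairwise disjoint orbits. Generic maps
are dense, since the others lie in countably many proper algebraic subsets.

\medskip
\noindent{\bf The quotient torus.} Let $a$ be an attracting periodic point of
$f$, of period $P$ and multiplier $\lambda\neq0$. Put $F=f^P$. The
linearizing map $\phi$, with $\phi\circ F=\lambda\phi$, is defined at all
points whose $F$-orbit tends to $a$. Put $T=\C^*/\lambda^{\Z}$. A point $z$
which is attracted to the cycle without landing on it has a well-defined
image $\pi(z)\in T$. The images of critical points are the \emph{punctures}.
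We use two standard facts.
\begin{enumerate}
\item Remove from $\C$ the origin and the lifts of the punctures. Over what
remains, $\phi$ is a covering map.
\item The inverse of $\phi$ at $a$ extends to a maximal disk $|\zeta|<r$, and
homeomorphically to its closure. The image $\Delta$ of this disk has a
critical point of $F$ on its boundary (\cite{Mi1}, Lemma 8.5).
\end{enumerate}

\noindent{\bf Slopes.} Fix a logarithm $\ell$ of $\lambda$. A \emph{geodesic
of slope $p/q$} in $T$ is the image of a line of direction
$\omega=q\ell-2\pi ip$ in the $\log\zeta$-plane. It lifts to $q$ spirals in
$\C^*$, which multiplication by $\lambda$ permutes with rotation number $p/q$.

\subsection{An example}

The cubic polynomial $f_\lambda(z)=\lambda z(1-z)^2$ has critical points
$1/3$ and $c=1$, and $f_\lambda(c)=0$. For $0<|\lambda|<1$ it lies in the
hyperbolic component of $z^3$. Let $\lambda$ approach $e^{2\pi ip/q}$. The
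origin becomes parabolic with $q$ petals, and the Julia set closes in on it.
A very small perturbation of $f_\lambda$ can therefore carry the critical
value from the attractor to the boundary of its basin. If $\lambda$
approaches almost tangentially to the unit circle, this boundary spirals so
tightly that its dimension is at least about $2q/(q+1)$.

We shall reproduce this situation in an arbitrary component which is not of
disjoint type. The example has one inconvenient feature: every backward
orbit leaving the origin passes through $c$. We avoid this by spinning $c$
away from the attractor before making it land there.

\subsection{Main results}

\begin{thm}[Semi-algebraic or of full dimension]\label{thm:rat}
Let $\HH$ be a hyperbolic component of $\Rat_d$.
\begin{enumerate}
\item If $\HH$ is of disjoint type, then $\partial\HH$ is semi-algebraic of
real codimension one.
\item Otherwise $\Hdim\partial\HH=\dim\Rat_d$.
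\end{enumerate}
In moduli space, the boundary has dimension $4d-5$ in the first case and
$4d-4$ in the second.
\end{thm}

The Julia sets need not be connected, and $\HH$ need not be bounded in moduli
space.

\begin{thm}[The same for polynomials]\label{thm:poly}
Let $\HH$ be a hyperbolic component of $\Poly_d$ with connected Julia sets.
If $\HH$ is of disjoint type, then $\partial\HH$ is semi-algebraic of real
codimension one. Otherwise $\Hdim\partial\HH=\dim\Poly_d$.
\end{thm}

The first alternative is due to Milnor \cite{Mi2}. He conjectured that, in an
algebraic family, the Hausdorff dimension of $\partial\HH$ exceeds its
topological dimension unless every map in $\partial\HH$ has an indifferent
cycle; see \cite{CWY1}, Conjecture 1.2.

\begin{cor}[Milnor's conjecture]\label{cor:milnor}
The conjecture holds for all hyperbolic components of $\Rat_d$, and for all
hyperbolic components of $\Poly_d$ with connected Julia sets.
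\end{cor}

Shishikura \cite{Sh2} proved that the boundary of the Mandelbrot set has
dimension two, and Tan Lei \cite{Ta} and McMullen \cite{Mc2} extended this to
general bifurcation loci. These theorems do not locate the dimension on the
boundary of a prescribed component. Cao, Wang and Yin \cite{CWY1} proved
Milnor's conjecture for capture components in families of polynomials whose
attracting cycles are kept superattracting. They also describe a subset of
full dimension in the boundary of the polynomial component containing $z^d$;
see \cite{CWY2}.

Our proof moves a multiplier, so it says nothing about subfamilies in which
all multipliers are frozen. Full dimension fails in such families
\cite{CWY1}, and we do not settle Milnor's conjecture for them.

\medskip
\noindent{\bf Standing assumptions.} The theorems above come from a local
estimate, for which we assume:
\begin{enumerate}
\item[{\bf A1.}] $f_0$ is a generic map in a hyperbolic component
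$\HH\subset\PP$, and $a$ is an attracting periodic point of $f_0$, finite if
$\PP=\Poly_d$;
\item[{\bf A2.}] the cycle of $a$ attracts at least two critical points.
\end{enumerate}
Let $\partial^*\HH$ be the set of endpoints in $\partial\HH$ of paths in $\HH$
for which one critical point lands in an expanding invariant set and all
others converge to attracting cycles.

\begin{thm}[Dimension near a parabolic map]\label{thm:local}
Assume A1 and A2. For infinitely many $q$ there is a map $g\in\partial\HH$,
having a parabolic point with $q$ petals, such that every neighborhood $\NN$
of $g$ satisfies
\[
\Hdim(\NN\cap\partial^*\HH)\ \ge\ \dim\PP-\frac{2}{q+1}.
\]
\end{thm}

The construction also gives a result in the dynamical plane, which does not
need A2.

\begin{thm}[Thick basin boundaries]\label{thm:basin}
Assume A1. For every $\delta>0$, the point $a$ can be continued along a path
in $\HH$ to an attracting point whose Fatou component $U$ has
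$\Hdim\partial U>2-\delta$. In particular, on every hyperbolic component of
$\Rat_d$ the supremum of $\Hdim J(f)$ is $2$.
\end{thm}

\subsection{Outline of paper}

Step 1. Using the spinning deformation of Pilgrim and Tan Lei \cite{PT} and
one surgery, we find $f\in\HH$ for which a critical point $c$ lands on the
attracting cycle after a long time (\S\ref{sec:f}).

Step 2. For some large prime $q$, a geodesic of slope $p/q$ lifts to arcs with
distinct endpoints in the Julia set (\S\ref{sec:f}). This is true even when
the basin is infinitely connected.

Step 3. By a theorem of Cui and Tan Lei \cite{CT}, pinching this geodesic
gives a limit $g\in\partial\HH$ (\S\ref{sec:limit}). Near $g$, the multiplier
and the position of the orbit of $c$ are independent coordinates
(\S\ref{sec:coord}). The proof of independence is a variant of the
transversality arguments of Epstein \cite{Ep} and Levin \cite{Le}.

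Step 4. For suitable maps near $g$ we construct a Cantor set in the Julia set,
together with short paths in the basin leading to each of its points
(\S\ref{sec:cantor}). Raising dimension by parabolic implosion is
Shishikura's idea \cite{Sh2}, and the exponent $2q/(q+1)$ is McMullen's
\cite{Mc1}. The paths are what ties the Cantor set to the given component.

Step 5. We move the critical orbit along these paths, and transfer the
dimension to parameter space in the manner of \cite{Sh2}, \cite{Ta}
(\S\ref{sec:proof}).

An elementary estimate on orbits near a perturbed parabolic point is proved
in the Appendix.

\section{Construction of $f$}\label{sec:f}

\subsection*{Landing on the attractor}

\begin{prop}\label{prop:land}
Assume A1 and A2. There is a critical point $c$ in the basin of the cycle with
the following property. Let $\Pi\subset T$ be the set of punctures of the
other critical points. For every $N$, the map $f_0$ can be joined in $\HH$ to
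a map $f$ such that
\begin{enumerate}
\item $c$ is simple, lands on the cycle after more than $N$ steps, and meets
no other critical point on the way;
\item the multiplier is unchanged, and the other critical points in the basin
have infinite orbits and give the same punctures $\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z_1\in\partial\Delta$ be a critical point of $F$. Then $\pi(z_1)$ is the
puncture of one critical point of $f_0$. Let $c$ be any other critical point
in the basin.

\emph{Spinning.} Choose a simple closed curve $\gamma_1\subset T$ through
$\pi(z_1)$ and no other puncture, which lifts to a single spiral on which
$|\zeta|$ is monotone. Choose a parallel curve $\gamma$ through $\pi(c)$, with
an annular neighborhood missing $\gamma_1$ and $\Pi$. Spinning $c$ outward
along $\gamma$ gives a path $f_t=H_t\circ f_0\circ H_t^{-1}$ in $\HH$ with
constant multiplier. As in \cite{PT}, Lemma 2.1, its linearizing maps are
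$\phi_t=\tau_t\circ\phi\circ H_t^{-1}$. Here $\tau_t$ is a homeomorphism of
$\C$ which commutes with $\lambda$ and is the identity off the lift of the
annulus. For integer $t$, it is multiplication by $\lambda^{-t}$ on the lift
of $\gamma$.

The curve $\gamma_1$ lifts to an arc in $\overline\Delta$ from $a$ to $z_1$.
Its image under $H_t$ joins the attractor to a critical point of $f_t^P$, and
$|\phi_t|\le r$ on it. So the radius of the maximal linearization disk
remains at most $r$. On the orbit of $c$, however, the linearizing coordinate
is multiplied by $\lambda^{-t}$. For a large integer $t$, this orbit
therefore avoids the linearization domain up to time $N+P+1$. Call this map
$f$, and let $F,\phi,\Delta,r$ now refer to it. It is still generic.

\emph{Surgery.} Let $B\subset\Delta$ be the disk $|\phi|<\rho$, where
$|\lambda|r<\rho<r$ and $\partial B$ misses the critical orbits. The component
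of $F^{-1}(B)$ containing $\overline B$ contains $\overline\Delta$. It
therefore maps with degree at least two, and contains a preimage of $a$
outside $\overline B$. It follows that every component of
$F^{-1}(B)\setminus\overline B$ contains a non-periodic preimage of $a$ under
$F$. No orbit of $f$ visits $F^{-1}(B)\setminus\overline B$ twice.

Let $n>N+P+1$ be the first time at which $f^n(c)\in B$. Let $E$ be the
component of $F^{-1}(B)\setminus\overline B$ containing $f^{n-P}(c)$, and let
$E'$ be the component of $f^{-(n-P-1)}(E)$ containing $v=f(c)$. Choose
$v'\in E'$ with $f^{n-1}(v')=a$. Since $f$ is generic, the orbit of $v'$
contains no critical point. Choose a smooth isotopy $\sigma_s$, $0\le s\le1$,
which starts at the identity and moves $v$ to $v'$. We take its support to be
a compact subset of $E'$ missing the other critical orbits.

Pull back the standard conformal structure by $\sigma_s\circ f^j$ on
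$f^{-j}(E')$ for each $j\ge1$, and keep it elsewhere. These sets are disjoint
from each other and from $E'$. The resulting structure is bounded, continuous
in $s$, and invariant under $\sigma_s\circ f$. Straightening it, as in
\cite{Sh1}, gives a path in $\PP$. All critical orbits converge to attracting
cycles, so the path lies in $\HH$. The straightening map is conformal near
$a$, and the other critical orbits have not been altered. The map at $s=1$
has the required properties.
\end{proof}

\subsection*{Choosing the curve}

Let $f$ be hyperbolic, and let $\gamma\subset T$ be a geodesic of slope $p/q$
missing the punctures. The inverse of $\phi$ at $a$ continues along the $q$
spirals over $\gamma$. This gives $q$ disjoint arcs issuing from $a$, permuted
cyclically by $F$. By hyperbolicity each arc ends at a repelling fixed point
of $F^q$. Call $\gamma$ \emph{good} for $f$ if these $q$ endpoints are
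distinct.

\begin{prop}[Good geodesics exist]\label{prop:good}
Given $d$, $P$, $(T,\Pi)$ and $Q$, there is a finite list of geodesics in
$T\setminus\Pi$, whose slopes have prime denominators greater than $Q$, with
the following property. If a hyperbolic map of degree $d$ has a cycle of
period $P$ with punctured torus $(T,\Pi)$, then some geodesic in the list is
good for it.
\end{prop}

\begin{proof}
Choose $d^P+2$ distinct numbers in $(0,1/2)$. Approximate them by fractions
whose denominators are distinct large primes, and take geodesics of these
slopes missing $\Pi$. Any two of them cut $T$ into parallelograms. If the
primes are large, the parallelograms are so small that each contains at most
one puncture.

Suppose that none is good. The endpoints belonging to one geodesic form an
$F$-orbit whose period divides a prime, so they all equal one fixed point of
$F$. There are at most $d^P+1$ fixed points. Hence two geodesics
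$\gamma,\gamma'$, of slopes $p/q\ne p'/q'$, lead to the same point $x$.

Let $T_x$ be the quotient torus of the repelling fixed point $x$. The ends of
the arcs project to simple closed curves $\tilde\gamma,\tilde\gamma'$ in
$T_x$, and $\pi$ maps these bijectively to $\gamma,\gamma'$. The $q$ arcs over
$\gamma$ have opposite cyclic orders at $a$ and at $x$. So $F$ permutes them
at $x$ with rotation number $-p/q$, and $\tilde\gamma$ is homotopic to a
geodesic of slope $\tilde p/q\equiv-p/q \pmod 1$. The same holds for
$\gamma'$. Since $|p/q-p'/q'|<1/2$,
\[
\#(\tilde\gamma\cap\tilde\gamma')
\ \ge\ qq'\Big|\frac{\tilde p}{q}-\frac{\tilde p'}{q'}\Big|
\ \ge\ qq'\Big|\frac pq-\frac{p'}{q'}\Big|
\ =\ \#(\gamma\cap\gamma').
\]
Thus every point of $\gamma\cap\gamma'$ comes from a point of
$\tilde\gamma\cap\tilde\gamma'$.

Let $\zeta\in\C^*$ be a crossing of a spiral over $\gamma$ with a spiral over
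$\gamma'$. We have just shown that the two continuations of $\phi^{-1}$ agree
at $\lambda^{-k}\zeta$ for large $k$. Applying $F^k$, they agree at $\zeta$.
So $\phi$ has a continuous section over the whole grid of spirals, and on
$|\zeta|<r$ this section takes its values in $\Delta$.

Let $z_1\in\partial\Delta$ be a critical point of $F$, hence of $\phi$. Let
$\Sigma$ be the cell of the grid containing $\zeta_1=\phi(z_1)$. Then $\phi$
is a covering over $\overline\Sigma\setminus\{\zeta_1\}$. The set
$\overline\Sigma\cap\{|\zeta|<r\}$ is convex in the coordinate $\log\zeta$ and
meets $\partial\Sigma$. The branch of $\phi^{-1}$ on it with values in
$\Delta$ closes up along $\partial\Sigma$, because of the section. It
therefore extends holomorphically across $\zeta_1$, with value $z_1$. This
contradicts $\phi'(z_1)=0$.
\end{proof}

\noindent{\bf The choice of $f$ and $\gamma$.} Given $Q\ge5$, take the list of
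Proposition \ref{prop:good}. Apply Proposition \ref{prop:land} with $N$ equal
to $P$ times the square of the largest denominator in the list. Let $f$ be the
resulting map, and let $\gamma$ be a good geodesic for it, of slope $p/q$.
Then $c$ needs more than $Pq^2$ steps to reach the cycle.

\begin{lemma}\label{lem:tree}
The components of $\pi^{-1}(\gamma)$ are arcs, and no finite union of their
closures separates the sphere.
\end{lemma}

\begin{proof}
The closures of the $q$ arcs at $a$ form a star $S_0$, which $F$ maps
homeomorphically to itself. Put $S_j=f^j(S_0)$ for $0\le j<P$. If two of these
stars met, they would share an endpoint, and then by $F$-invariance all $q$
endpoints. The rotation numbers of $F$ at their centers would be opposite.
Both equal $p/q$ and $q$ is odd, so this is impossible.

The stars are therefore disjoint. Each contains at most one critical value of
$f^k$, namely its center. Hence $f^{-k}(\bigcup S_j)$ is a disjoint union of
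trees. Any finite union as in the statement lies in such a set.
\end{proof}

\section{Limits of pinching, I}\label{sec:limit}

Let $A\subset T$ be a flat annulus with core $\gamma$, whose closure misses
$\Pi$. \emph{Pinching} stretches $A$ perpendicularly to its core, without
twisting, so that its modulus tends to infinity. Lifting the Beltrami
coefficients by $\pi$ gives a path $f_t=h_t\circ f\circ h_t^{-1}$ in $\HH$.
The property in Lemma \ref{lem:tree} implies that $A$ is
\emph{non-separating} in the sense of \cite{CT}. We use the following result.

\begin{thm}[Cui and Tan Lei; \cite{CT}, Theorem 1.5]
Let $f_t=h_t\circ f\circ h_t^{-1}$ be a pinching path of a geometrically finite
rational map, supported on a non-separating multi-annulus. With suitable
normalizations, $f_t$ converges uniformly to a rational map $g$, and $h_t$
converges uniformly to a continuous surjection $h$ of the sphere.
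\end{thm}

Thus $h\circ f=g\circ h$. For polynomials we may arrange that $h_t$ fixes
$\infty$, so that $g\in\PP$ in both cases. Put $\lambda_0=e^{2\pi ip/q}$. For
$\lambda$ near $\lambda_0$ write
\[
\eta=-q^2\log(\lambda/\lambda_0),\qquad \mu=e^{\eta}=\lambda^{-q^2}.
\]

\begin{prop}[The limit]\label{prop:limit}\mbox{}
\begin{enumerate}
\item The multiplier $\lambda_t$ tends to $\lambda_0$, and $\arg\eta_t\to0$.
\item The point $h(a)$ is parabolic of period $P$, with exactly $q$ petals.
\item Every critical point of $g$ other than $h(c)$ lies in an attracting basin
or in the basin of this parabolic cycle.
\item The critical point $h(c)$ is simple. It lands on the parabolic cycle after
more than $Pq^2$ steps, and meets no other critical point on the way.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the lattice of $T$ in the $\log\zeta$-plane. A small circle about $a$
crosses $A$ exactly $q$ times. Adding $m$ to the modulus of $A$ therefore
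leaves the period $\omega=q\ell-2\pi ip$ unchanged, and replaces the period
$2\pi i$ by $2\pi i-iqm\omega$. After rescaling the latter to $2\pi i$, we
obtain $1/\omega_t=1/\omega-qm/2\pi$. Since $\eta_t=-q\omega_t$ and
$m\to\infty$, this proves (1).

The points of the cycle converge to fixed points of $g^P$ with multiplier
$\lambda_0\ne1$. These are simple fixed points, so no two points of the cycle
have the same limit. The other attracting cycles keep their multipliers, so
their images under $h$ attract the images of their critical points. The
critical points of $g$ are the images under $h$ of those of $f$.

Put $O=\pi^{-1}(T\setminus\overline A)$. The maps $h_t$ are conformal on $O$,
so on each component $h$ is univalent or constant. Every component eventually
maps to one containing one of the $q$ spiral strips at $a$, and $F$ permutes
these strips cyclically. Hence all components lie in one grand orbit, and the
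same alternative holds on all of them.

If $h$ were constant on the strips, its value would be $h(a)$. Every critical
point of $g$ would then have a finite orbit or converge to an attracting
cycle. This is impossible, because each cycle of parabolic basins contains a
critical point. So $h$ is univalent on each component of $O$. The set $h(O)$
is open and its orbits converge to the parabolic cycle. It therefore lies in
the parabolic basin, and in the grand orbit of a single Fatou component. This
proves (3). It also shows that there is just one cycle of petals, which gives
(2).

The point $h(c)$ lands on the parabolic cycle. By (3), it is simple and meets
no other critical point. Suppose that $h(f^j(c))=h(a')$ for a point $a'$ of the
cycle of $f$. Choose $k$ so that $f^{j+kP}(c)$ is periodic; then it equals
$a'$. For large $t$, the map $f_t^{kP}$ is injective on a fixed neighborhood of
$h(a')$. It takes the same value at $h_t(f^j(c))$ and at $h_t(a')$, so
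$f^j(c)=a'$. The landing time is thus the same for $g$ as for $f$.
\end{proof}

From now on we write $a,c$ for $h(a),h(c)$, and $f$ denotes a variable map near
$g$. We write $G=f^{Pq}$, also when $f=g$.

\section{Limits of pinching, II}\label{sec:coord}

\subsection*{Coordinates}

The point $a$, its multiplier $\lambda$, and the critical point $c$ depend
holomorphically on $f$ near $g$. Removing non-resonant terms, we get a local
coordinate $z$ at $a$, holomorphic in $f$, in which
$f^P(z)=\lambda z(1+bz^q+O(z^{2q}))$. We have $b\ne0$, since $g$ has exactly $q$
petals. Put $w=z^{-q}$. After rescaling $z$,
\begin{equation}\label{eq:nf}
|w\circ G-(\mu w+1)|\le \frac{C_0}{|w|},\qquad
|w\circ G^{-1}-\mu^{-1}(w-1)|\le\frac{C_0}{|w|}
\end{equation}
for $|w|>R_0$, uniformly for $f$ near $g$. Here and below, $G^{-1}$ is the local
inverse fixing $a$. We take $R_0\ge\max(1,10C_0)$.

Fix $n$ with $g^n(c)=a$, and put
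\[
u(f)=z(f^n(c)).
\]

\begin{prop}[Independence]\label{prop:indep}
The differentials $d\lambda$ and $du$ are linearly independent at $g$.
\end{prop}

\begin{proof}
Let $B$ be a small disk in the parabolic basin, disjoint from its forward
images. Let $Z$ be a smooth vector field on the sphere which is holomorphic off
$B$ and vanishes on the cycle $a_0,\dots,a_{P-1}$. For polynomials, let it also
vanish at infinity. Cutting off a rational vector field with its pole in $B$,
we can prescribe finitely many further values and derivatives of $Z$ on
$J(g)$.

The Beltrami coefficient $\nu=\sum_{j\ge0}(g^j)^*\bar\partial Z$ is bounded,
because its terms have disjoint supports. Let $H_s$ and $K_s$ be quasiconformal
maps with coefficients $s\nu$ and $s\,g^*\nu$, holomorphic in $s$ and equal to
the identity at $s=0$. For polynomials, let them fix infinity. Then
$f_s=H_s\circ g\circ K_s^{-1}$ is a holomorphic family in $\PP$. A dot will
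denote the derivative at $s=0$. Put $X=\dot H$. Since
$\nu-g^*\nu=\bar\partial Z$, we may normalize $K_s$ so that $\dot K=X-Z$. Then
\begin{equation}\label{eq:fdot}
\dot f=X\circ g-g'X+g'Z .
\end{equation}

As $Z$ vanishes on the cycle and $\lambda_0\ne1$, (\ref{eq:fdot}) gives
$\dot a_i=X(a_i)$. Put $v_j=f_s^j(c)$. Then $\dot v_1=X(v_1)$, and
\[
\dot v_{j+1}-X(v_{j+1})=g'(v_j)\big(\dot v_j-X(v_j)+Z(v_j)\big).
\]
If $Z(v_j)=0$ for all $j\ge2$, it follows that $\dot u$ is a nonzero multiple of
$(g^{n-1})'(v_1)Z(v_1)$. By Proposition \ref{prop:limit}(4),
$(g^{n-1})'(v_1)\neq0$.

To compute $\dot\lambda$, use charts centered at the moving points of the
cycle, so that $X(a_i)=0$. Iterating (\ref{eq:fdot}) gives
\[
\dot G(z)=X(G(z))-G'(z)X(z)+qz\sum_iZ'(a_i)+O(z^2).
\]
Now $G(z)=z+O(z^2)$, and $X$ has modulus of continuity $t\log(1/t)$. So the
first two terms together are $o(z)$. The derivative of $\lambda^q$ is therefore
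$q\sum_iZ'(a_i)$.

The numbers $Z(v_1)$ and $\sum_i Z'(a_i)$ can be prescribed independently, and
the result follows.
\end{proof}

We may thus use coordinates $(\lambda,u,y)$ on $\PP$ near $g$, where $y$ stands
for the remaining variables and $g=(\lambda_0,0,0)$.

\subsection*{A returning branch}

The \emph{right cone} at a point $w_0$ is the closed sector
$w_0+\{|\arg t|\le\pi/4\}$. The \emph{left cone} is the opposite sector. We say
that a cone is \emph{$R$-free} if it misses the disk $|w|\le R$. For $g$ we have
$\mu=1$. By (\ref{eq:nf}), an $R_0$-free right cone at $w(z)$ contains the
values of $w$ along the forward orbit of $z$, and $z$ is in the parabolic
basin. An $R_0$-free left cone likewise contains the backward orbit.

\begin{lemma}\label{lem:branch}
For the map $g$ there exist
\begin{enumerate}
\item domains $W\subset W'$ near $a$, which $w$ maps univalently onto
concentric round disks in $\{\re w<-2R_0\}$, of radii $\rho\ge10$ and $2\rho$;
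\item a closed disk $V=\{|z|\le r_0\}$, and an inverse branch $\psi$ of an
iterate of $G$, univalent near $V$, with $\psi(V)\subset W$;
\item points $b_0$ and $b_1$, with $w(b_0)\in i(3R_0,\infty)$, $b_1\in V$ and
$w(b_1)\in(R_0,\infty)$;
\item a path $\beta$ from $b_0$ to $\psi(b_1)$ in the parabolic basin, along
which all left cones are $R_0$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a radial segment ending at $z=0$ on which $w$ is real and greater than
$R_0$. It lies in a component $U_0$ of the immediate basin, and
$G:U_0\to U_0$ has degree at least two. By Proposition \ref{prop:limit}, $a$ is
not a critical value of $G^q$. So if $V$ is small, at least $2^q$ inverse
branches of $G^q$ on $V$ send the end of the segment into $U_0$. They take
distinct values at $a$. At most $q^2+1$ of these values lie in the closure of
the postcritical set, namely $a$ and points of the orbit of $c$. Since
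$2^q>q^2+1$, we can choose a branch $\psi_1$ and shrink $V$ so that $\psi_1(V)$
misses this closure. Let $b_1\in V$ be a point of the segment.

Choose $b_0\in U_0$, not postcritical, with $w(b_0)\in i(3R_0,\infty)$. Join it
to $\psi_1(b_1)$ by a path $\beta_1$ in $U_0$ missing the postcritical set. Put
$z_m=G^{-m}(b_0)$. Then $\re w(z_m)\le-m/2$ and $|w(z_m)|\asymp m$. In the
coordinate $w$, the derivative of $G$ is $1+O(|w|^{-2})$. Hence in the
coordinate $z$ we have $|z_m|\asymp m^{-1/q}$ and
$|(G^{-m})'(b_0)|\asymp m^{-1-1/q}$.

Continue $G^{-m}$ along $\beta_1$, and then over a neighborhood of $\psi_1(V)$.
The continuation is univalent on each disk of a fixed finite chain. By Koebe's
theorem, the images of $\beta_1$ and $\psi_1(V)$ lie within $O(m^{-1-1/q})$ of
$z_m$. In the coordinate $w$ this is a bounded distance. For large $m$ they
therefore lie in a domain $W$ as in (1).

Let $\psi$ be $\psi_1$ followed by this continuation. The backward images of
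the segment from $b_0$ to $G(b_0)$ form a path from $b_0$ to $z_m$, in the basin
and with $R_0$-free left cones. Let $\beta$ be this path followed by the image
of $\beta_1$.
\end{proof}

\noindent{\bf The polydisk $\NN$.} Fix a polydisk $\NN$ of radius
$\varepsilon_0$ about $g$ in the coordinates $(\lambda,u,y)$. Take it so small
that the following hold for $f\in\NN$.
\begin{itemize}
\item The estimates (\ref{eq:nf}) are valid. The branch $\psi$ continues to a
branch $\psi_f$, uniformly close to it near $V$, with $\psi_f(V)\subset W$.
\item Let $\beta_f$ be $\beta$ followed by the segment from $\psi(b_1)$ to
$\psi_f(b_1)$, both read in the coordinate $z$. Then $\beta_f$, and each
critical point coming from the parabolic basin of $g$, is sent by a fixed
iterate into a fixed bounded subset of $\{\re w>2R_0\}$.
\item The critical points coming from attracting basins remain attracted.
\end{itemize}

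Fix $\varepsilon\in(0,1)$. For small $\eta_0>0$ put
\[
\Omega=\{\eta:\ 0<|\eta|<\eta_0,\ \re\eta\ge|\eta|^{2-\varepsilon}\},
\qquad Y=\frac1{|\mu-1|}.
\]

\begin{lemma}\label{lem:inH}
Let $\eta_0$ be small, $f\in\NN$ and $\eta\in\Omega$. Then $a$ is attracting,
$\beta_f$ lies in its basin, and all critical points other than $c$ converge to
attracting cycles. If also $u=0$, then $f\in\HH$.
\end{lemma}

\begin{proof}
We have $|\lambda|<1$ because $\re\eta>0$. The rest of the first assertion
follows from Lemma \ref{lem:orbits}(1) and the choice of $\NN$. So the set of
maps in $\NN$ with $\eta\in\Omega$ and $u=0$ consists of hyperbolic maps. It is
connected. By Proposition \ref{prop:limit}(1), it contains the end of the
pinching path.
\end{proof}

\section{Construction of the Cantor set}\label{sec:cantor}

Let $\Omega'$ be the part of $\Omega$ where $\re\eta\le2|\eta|^{2-\varepsilon}$.

\begin{prop}[An accessible Cantor set]\label{prop:cantor}
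For each small $r_1>0$ there is $\kappa>0$ such that the following holds when
$\eta_0$ is small enough. Fix $\lambda$ with $\eta\in\Omega'$. There is a finite
set $I$ with $\#I\ge Y^{2-\varepsilon}/50$, and for each word
$\kk\in I^{\mathbb N}$ and each $f=(\lambda,u,y)\in\NN$ there is a path
\[
\Gamma_\kk(f,\cdot):[0,\infty]\to\{|z|\le r_1\},
\]
with these properties.
\begin{enumerate}
\item $\Gamma_\kk(f,t)$ is continuous in $(f,t)$ and holomorphic in $(u,y)$.
\item The path starts at $z=0$ and lies in the basin of $a$ for $t<\infty$. Its
endpoint $x_\kk(f)$ lies in an expanding invariant subset of $J(f)$.
\item If the longest common initial part of $\kk$ and $\kk'$ has length $j$, then
\[
|x_\kk(f)-x_{\kk'}(f)|\ge\big(\kappa Y^{-1-1/q}\big)^{j+1}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $V_1=\{|z|<r_1\}\subset V$ be so small that $w(\psi_f(V_1))$ has diameter
less than $1/2$ for all $f\in\NN$. Put $k_0=Y^{2-\varepsilon}/20$, and let $I$ be
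the set of integers in $[k_0/2,k_0]$. Implied constants below do not depend on
$f$, $Y$ or $k$.

\emph{The contractions.} Let $k\in I$. By Lemma \ref{lem:orbits}(2), $G^{-k}$ is
defined and univalent on $W'$. On its image both $|w|$ and $|w-w_*|$ are
comparable to $Y$, where $w_*=-1/(\mu-1)$. There
\[
|w\circ G-w|=|\mu-1|\,|w-w_*|+O(1/Y)\asymp1 .
\]
Since $G(z)/z$ is close to $1$, it follows that $|G(z)-z|\asymp Y^{-1-1/q}$ on
the image. The center of $W$ and its image under $G$ are two points of $W$ at a
definite distance. We have just seen that their images under $G^{-k}$ are at
distance comparable to $Y^{-1-1/q}$. By Koebe's theorem, the maps
\[
S_k=G^{-k}\circ\psi_f
\]
satisfy $|S_k'|\asymp Y^{-1-1/q}$ on $V_1$. Their images lie in
$\{|z|=O(Y^{-1/q})\}$. For large $Y$ they are strong contractions of $V_1$ into
$\frac12V_1$.

The sets $S_k(V_1)$ are pairwise disjoint. Otherwise some $G^{-j}$ with
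$1\le j\le k_0$ would send a point of $\psi_f(V_1)$ into $\psi_f(V_1)$. Lemma
\ref{lem:orbits}(2) excludes this: for $j\le Y/20$ the real part of $w$ drops by
at least $3/4$, and for larger $j$ we have $|w|\ge Y^\varepsilon/200$.

Put $x_\kk=\lim S_{k_1}\circ\dots\circ S_{k_j}(0)$. The $S_k$ are contracting
inverse branches of iterates of $f$, so these points and their forward images
form an expanding subset of $J(f)$. By Koebe's theorems there is $\kappa>0$ such
that the sets $S_k(\frac12V_1)$ are at mutual distance at least
$\kappa Y^{-1-1/q}$, and
$|S_k(z)-S_k(z')|\ge\kappa Y^{-1-1/q}|z-z'|$ on $\frac12V_1$. This gives (3).

\emph{The paths.} We first join $0$ to $S_k(0)$. Choose a constant $R>|w(b_0)|$,
with $R\ge 4R_0$, so large that $\{|w|>R/4\}\subset\frac12V_1$. Let $b$ be the
point of the segment from $0$ to $b_0$ with $w(b)=iR$. Let $L$ be the segment
from $b$ to $G(b)$ in the coordinate $w$. Along $L$ both cones are
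$(R/4)$-free. By Lemma \ref{lem:orbits}, the arcs $G^j(L)$, $j\ge-k$, form a
path from $0$ to $G^{-k}(b)$ which lies in $\frac12V_1$ and in the basin of $a$.

Next, join $b$ to $\psi_f(0)$ by the segment from $b$ to $b_0$, then $\beta_f$,
then the image under $\psi_f$ of the segment from $b_1$ to $0$. This path lies
in the basin. For the first and last pieces this follows from Lemma
\ref{lem:orbits}(1), and for the middle piece from Lemma \ref{lem:inH}. Along
the path $|w|$ is bounded and the left cones are $R_0$-free. So $G^{-k}$ is
defined on it, and carries it to a path in $\frac12V_1$ from $G^{-k}(b)$ to
$S_k(0)$.

Together these give a path $\Gamma_k$ from $0$ to $S_k(0)$, in $\frac12V_1$ and
in the basin. Each piece has a parametrization which is holomorphic in
$(u,y)$. Let $\Gamma_\kk$ be the concatenation of
\[
\Gamma_{k_1},\quad S_{k_1}(\Gamma_{k_2}),\quad
S_{k_1}\circ S_{k_2}(\Gamma_{k_3}),\quad\dots
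\]
It converges uniformly to $x_\kk$, and satisfies (1) and (2).
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The prime $q$ may be taken arbitrarily large, and $\NN$ arbitrarily small. Apply
Proposition \ref{prop:cantor} with $r_1\le\varepsilon_0/10$. Fix $\lambda$ with
$\eta\in\Omega'$, and fix $y$. We regard $\Gamma_\kk$ and $x_\kk$ as functions
of $u$.

The holomorphic map $u\mapsto\Gamma_\kk(u,t)$ sends the disk
$|u|<\varepsilon_0$ into the disk $|u|\le\varepsilon_0/10$. On the smaller disk
its derivative is at most $1/2$ in modulus. It therefore has a unique fixed
point $u_\kk(t)$, which is continuous in $t\in[0,\infty]$, with $u_\kk(0)=0$.
For the map $f=(\lambda,u_\kk(t),y)$, the fixed point equation says that
\[
f^n(c)=\Gamma_\kk(f,t)
\]
in the coordinate $z$. If $t<\infty$, then $c$ is attracted to the cycle of $a$,
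and $f$ is hyperbolic by Lemma \ref{lem:inH}. By the same lemma the path of
maps starts in $\HH$, so it stays in $\HH$ for all finite $t$. At $t=\infty$ the
point $c$ lands in an expanding set. Writing $u_\kk=u_\kk(\infty)$, we conclude
that
\[
(\lambda,u_\kk,y)\in\partial^*\HH\quad\text{for every word }\kk.
\]

Suppose that $\kk$ and $\kk'$ have a longest common initial part of length $j$.
Put $\theta=\kappa Y^{-1-1/q}$. Since $u_\kk=x_\kk(u_\kk)$, and similarly for
$\kk'$,
\[
\theta^{j+1}\le|x_\kk(u_\kk)-x_{\kk'}(u_\kk)|
\le|u_\kk-u_{\kk'}|+|x_{\kk'}(u_{\kk'})-x_{\kk'}(u_\kk)|
\le\tfrac32|u_\kk-u_{\kk'}|.
\]
Push the uniform Bernoulli measure on $I^{\mathbb N}$ forward by
$\kk\mapsto u_\kk$. A set of diameter less than $\frac23\theta^{j}$ receives
mass at most $(\#I)^{-j}$. By the mass distribution principle,
\begin{equation}\label{eq:dim}
\Hdim\{u_\kk\}\ \ge\ \frac{\log\#I}{\log(1/\theta)}
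\ \ge\ \frac{2-\varepsilon}{1+1/q}-o(1)\qquad\text{as }\eta_0\to0 .
\end{equation}

This holds for all $(\lambda,y)$ in a nonempty open set. If a subset of
$\R^m\times\R^2$ has fibers of dimension at least $s$ over an open subset of
$\R^m$, its dimension is at least $m+s$ (\cite{Ma}, Theorem 7.7). Letting
$\eta_0\to0$ and then $\varepsilon\to0$, we obtain
\[
\Hdim(\NN\cap\partial^*\HH)\ \ge\ \dim\PP-2+\frac{2q}{q+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rat} and \ref{thm:poly}]
If $\HH$ is not of disjoint type, some cycle of a generic map in $\HH$ attracts
two critical points. For a polynomial with connected Julia set this cycle is
finite. Let $q\to\infty$ in Theorem \ref{thm:local}.

For completeness we recall the other case. If $\HH$ is of disjoint type, it is a
component of the set of maps having the maximal number of attracting cycles,
all of period below some bound. This set is semi-algebraic, and so are $\HH$ and
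$\partial\HH$. The boundary has empty interior and separates $\HH$ from the
other hyperbolic components. Its codimension is therefore one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:milnor}]
On the boundary of a component of disjoint type, one of the attracting cycles
has become indifferent. For any other component $\Hdim\partial\HH=\dim\PP$. A
closed set with empty interior has topological dimension at most $\dim\PP-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basin}]
Suppose first that A2 holds. Take $f\in\NN$ with $u=0$ and $\eta\in\Omega'$. Then
$f\in\HH$. The paths $\Gamma_\kk$ show that every $x_\kk(f)$ lies on the boundary
of the Fatou component of $a$. By Proposition \ref{prop:cantor}(3), the set of
these points satisfies the bound (\ref{eq:dim}), which can be made arbitrarily
close to $2$.

If A2 fails, omit Proposition \ref{prop:land} and pinch a good geodesic for $f_0$
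itself. The arguments of \S\S\ref{sec:limit}--\ref{sec:cantor} apply with every
reference to $c$ and $u$ deleted, and give the same conclusion.
\end{proof}

\section{Appendix: orbits near a perturbed parabolic point}

Let $G$ satisfy (\ref{eq:nf}). Recall that $\mu=e^\eta$, $Y=1/|\mu-1|$ and
$w_*=-1/(\mu-1)$, so that $|w_*|=Y\sim1/|\eta|$. The affine map $w\mapsto\mu w+1$
moves points along spirals about $w_*$. For $\eta\in\Omega'$, successive turns
near the origin are about $Y^\varepsilon$ apart, while the error terms add up to
only $O(\log Y)$ per turn.

\begin{lemma}\label{lem:orbits}
Fix $\varepsilon\in(0,1)$ and $R\ge R_0$. The following hold if $|\eta|$ is small
enough and $\re\eta\ge|\eta|^{2-\varepsilon}$.
\begin{enumerate}
\item Put $w_k=w(G^k(z))$. Suppose that $w_0\in(R,\infty)$, or that
$|w_0|\le\log Y$ and the right cone at $w_0$ is $R$-free. Then $|w_k|>R$ for all
$k$, and $w_k\to\infty$ uniformly.
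\item Assume also that $\re\eta\le2|\eta|^{2-\varepsilon}$. Put
$w_k=w(G^{-k}(z))$ and $k_0=Y^{2-\varepsilon}/20$. Suppose that
$|w_0|\le\log Y$ and the left cone at $w_0$ is $R$-free. Then $w_k$ is defined and
$|w_k|>R$ for $k\le k_0$. Moreover:
\begin{itemize}
\item $\re w_k\le\re w_0-3k/4$ for $k\le Y/20$;
\item $|w_k|\ge Y^\varepsilon/200$ for $Y/20\le k\le k_0$;
\item $|w_k|\asymp|w_k-w_*|\asymp Y$ for $k_0/2\le k\le k_0$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
In the region $R_0<|w|\le Y/10$, a forward step differs from $1$, and a backward
step from $-1$, by at most $1/4$. So if $|w_0|\le Y/50$, the orbit stays in its
cone and in this region up to time $Y/20$. This gives all the assertions for
those times.

Next we claim that, as long as the orbit stays in $|w|>R_0$,
\begin{equation}\label{eq:sum}
\sum_{j<k}\frac1{|w_j|}\le C\Big(1+\frac kY\Big)\log Y .
\end{equation}
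The times with $|w_j|\ge Y/20$ contribute at most $20k/Y$. During a run of
consecutive times in $|w|\le Y/10$, the real part of $w_j$ moves monotonically,
by at least $3/4$ at each step. Such a run contributes $O(\log Y)$. Apart from
the first one, a run which reaches $|w|<Y/20$ has length at least $Y/30$. This
proves (\ref{eq:sum}).

Put $\xi_k=|w_k-w_*|$, so that $|w_k|\ge|\xi_k-Y|$.

(1) We have $\xi_{k+1}\ge|\mu|\xi_k-C_0/|w_k|$ and
$|\mu|-1\ge\frac12Y^{\varepsilon-2}$. As long as $\xi_j\ge Y/2$ and $|w_j|>R$ for
$j<k$, summing and using (\ref{eq:sum}) gives
\begin{equation}\label{eq:fwd}
\xi_k\ \ge\ \xi_0+\tfrac15kY^{\varepsilon-1}-C\log Y .
\end{equation}
If $|w_0|\le\log Y$, then $\xi_0\ge Y-\log Y$. If $w_0>0$, then
$\xi_0^2\ge Y^2+w_0^2-2w_0$, because $\re w_*\le1$. In both cases
$\xi_0\ge Y-\log Y$, and (\ref{eq:fwd}) keeps $\xi_k$ above $Y/2$. For
$k\ge Y/20$ it gives $|w_k|\ge Y^\varepsilon/200>R$. The earlier times were
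treated above, unless $w_0>Y/50$. In that case $\xi_0\ge(1+10^{-4})Y$, and
(\ref{eq:fwd}) gives $|w_k|>R$ directly. By induction (\ref{eq:fwd}) holds for
all $k$, so $w_k\to\infty$.

(2) Now $\xi_{k+1}=|\mu|^{-1}\xi_k+O(1/|w_k|)$, and $1-|\mu|^{-1}$ lies between
$\frac12Y^{\varepsilon-2}$ and $3Y^{\varepsilon-2}$. As long as
$Y/2\le\xi_j\le2Y$ and $|w_j|>R$ for $j<k$, we obtain in the same way
\[
Y-7kY^{\varepsilon-1}-C\log Y\ \le\ \xi_k\ \le\
Y-\tfrac15kY^{\varepsilon-1}+C\log Y .
\]
For $k\le k_0$ this keeps $\xi_k$ between $Y/2$ and $2Y$. For $k\ge Y/20$ it gives
$|w_k|\ge Y^\varepsilon/200>R$, so the induction continues up to $k_0$. For
$k\ge k_0/2$ it gives $Y/250\le|w_k|\le2Y$.
\end{proof}

\end{document}
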